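\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Lane--Emden problems with unbounded energy]{Asymptotic profile of positive solutions of planar Lane--Emden problems with unbounded energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study, as $p\to+\infty$, families $u_p$ of solutions of
\[
-\Delta u=u^p\ \text{ in }\Omega,\qquad u>0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,
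\]
in a smooth bounded domain $\Omega\subset\R^2$. Their behavior is known when $\beta_p=p\int_\Omega|\nabla u_p|^2$ is bounded. We describe the remaining case $\beta_p\to+\infty$. The solutions concentrate along finitely many trajectories of a holomorphic quadratic differential, with an explicit height and an explicit local profile. We deduce that $\|u_p\|_\infty\to\sqrt e$ if and only if $\beta_p=o(p)$, and that $\beta_p$ is quantized in multiples of $8\pi e$ as long as $\beta_p=o(\sqrt p)$. In an annulus the latter threshold is sharp, and every number in $[1,\sqrt e]$ is a limit of $\|u_p\|_\infty$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^2$ be a smooth bounded domain and $p>1$. We are concerned with the Lane--Emden problem
\begin{equation}\label{problem}
\left\{\begin{array}{ll}
-\Delta u=u^p&\text{in }\Omega\\
u>0&\text{in }\Omega\\
u=0&\text{on }\partial\Omega.
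\end{array}\right.
\end{equation}
To a family $(u_p)$ of solutions we associate the energy and the mass
\[
\beta_p:=p\int_\Omega|\nabla u_p|^2\,dx=p\int_\Omega u_p^{p+1}\,dx,\qquad M_p:=p\int_\Omega u_p^p\,dx .
\]
Our purpose is to describe $u_p$ as $p\to+\infty$ when no bound on $\beta_p$ is imposed.

We begin with what is known. Least energy solutions were studied by Ren and Wei \cite{RW1,RW2} and by Adimurthi and Grossi \cite{AG}. They concentrate at one point, and after scaling they converge to
\begin{equation}\label{U}
U(y)=-2\log\Big(1+\frac{|y|^2}{8}\Big),\qquad -\Delta U=e^U\ \text{ in }\R^2,\qquad \int_{\R^2}e^U=8\pi .
\end{equation}
De Marchis, Ianni and Pacella \cite[Theorem 1.1]{DIP} treated all families with $\beta_p$ bounded. They proved that, along a sequence, there are $k$ simple interior concentration points, located by a balance condition, that the local maxima tend to numbers $m_i\ge\sqrt e$, and that $\beta_p\to8\pi\sum m_i^2$. Their conjecture that $m_i=\sqrt e$ was proved by De Marchis, Grossi, Ianni and Pacella \cite{DGIP} and by Thizy \cite{T}. Thus, for bounded energy,
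\begin{equation}\label{known}
\|u_p\|_\infty\to\sqrt e,\qquad \beta_p\to 8\pi e\,k .
\end{equation}
Finer results on these solutions are in \cite{GILY,ILY}. The recent bubble tree analysis of Wang, Wei, Wu and Zhao \cite{WWWZ} allows changes of sign and needs no boundary condition. It assumes that $p\int|u_p|^{p-1}$ is bounded, which for \eqref{problem} again forces $\beta_p$ to be bounded.

Without any assumption on the energy, Kamburov and Sirakov \cite{KS} showed that $\|u_p\|_\infty$ and $\int_\Omega u_p^p$ are bounded, so that $\beta_p=O(p)$. They also proved that $\beta_p$ is bounded in strictly star-shaped domains, and Battaglia \cite{B} extended this to simply connected ones. In any other domain, the solutions with arbitrarily many peaks found by Esposito, Musso and Pistoia \cite{EMP} give, by a diagonal argument, families such that
\begin{equation}\label{unbounded}
\beta_p\to+\infty\quad\text{as }p\to+\infty .
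\end{equation}
Another example is the radial solution in an annulus, analyzed by Grossi \cite{G}. Its counterpart for the Liouville equation in doubly connected domains was constructed by Kowalczyk, Pistoia and Vaira \cite{KPV}; see also \cite{KPRV}.

As far as we know, general families satisfying \eqref{unbounded} have not been described before. The next theorem does this. Together with \cite{DIP,DGIP,T}, it covers every family of solutions of \eqref{problem}, up to sequences. We identify $\R^2$ with $\mathbb C$ and write $\partial_z=\frac12(\partial_1-i\partial_2)$.

\begin{theorem}\label{thm:main}
Let $(u_p)$ be a family of solutions of \eqref{problem} satisfying \eqref{unbounded}. Then $M_p\to+\infty$ and, along a sequence, $M_p/p\to t\in[0,+\infty)$. Moreover there exist a Lipschitz function $v$, positive in $\Omega$ and zero on $\partial\Omega$, such that $\mu:=-\Delta v$ is a probability measure with compact support $\Gamma\subset\Omega$, a holomorphic function $Q$ in $\Omega$ with a finite set $Z$ of zeros, and a set $\cS$ with $\Gamma\subset\cS\subset\Gamma\cup Z$, for which the following hold along the sequence.
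\begin{itemize}
\item[$(i)$] $pu_p/M_p\to v$ in $C^2_{loc}(\ov\Omega\setminus\cS)$ and in $W^{1,q}_0(\Omega)$ for $1\le q<2$.
\item[$(ii)$] $(\partial_zv)^2=Q$ a.e., and $v$ is the distance from $\partial\Omega$ in the metric $2|Q|^{1/2}|dz|$. The set $\Gamma$ is a finite union of analytic arcs, on each of which $v$ is constant and $Q\,dz^2\le0$. It contains a Jordan curve surrounding a hole of $\Omega$, and
\[
\mu=4|Q|^{1/2}\,\mathcal H^1|_\Gamma .
\]
\item[$(iii)$] $tv\le1$ in $\Omega$. If $m(x)$ denotes the unique solution in $[1,\sqrt e]$ of
\begin{equation}\label{height}
m(x)\big(1-2\log m(x)\big)=t\,v(x),
\end{equation}
then $\|u_p\|_{L^\infty(B_\delta(x))}\to m(x)$ for every $x\in\cS$ and every small $\delta>0$.
\item[$(iv)$] $\beta_p/M_p\to\int_\Gamma m\,d\mu$.
\item[$(v)$] Let $x\in\Gamma\setminus Z$, let $\xi\in\mathbb C$ be a unit tangent vector to $\Gamma$ at $x$, and let $\kappa=|Q(x)|^{1/2}/m(x)$. Along a further sequence there are $x_p\to x$, $c_p\in\R$ and $\tau\in[0,1]$ such that
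\begin{equation}\label{stuart}
p\,u_p\Big(x_p+\frac{\xi y}{M_p}\Big)-c_p\ \longrightarrow\ -2m(x)\log\big(\cosh\kappa y_2-\tau\cos\kappa y_1\big)
\end{equation}
in $L^1_{loc}(\R^2)$, and in $C^2_{loc}$ away from the singularities of the limit. If $m(x)>1$, then $\tau=1$.
\end{itemize}
\end{theorem}

The limits in \eqref{stuart} are the stream functions of Stuart's vortices \cite{St}. For $\tau=0$ they are one-dimensional, and for $\tau=1$ they describe a periodic row of point vortices.

When $m>1$, the solution splits into simple bubbles, although their number diverges. We call \emph{peak} of $u_p$ a local maximum point at which $u_p\ge1$.

\begin{theorem}\label{thm:peaks}
In the setting of Theorem \ref{thm:main}, assume that $t\max v<1$. Then for $p$ large $u_p$ has finitely many peaks $y_{1,p},\dots,y_{k_p,p}$, and:
\begin{itemize}
\item[$(i)$] $|y_{i,p}-y_{j,p}|\ge c/M_p$ for $i\ne j$, with $c>0$ independent of $p$. Uniformly in $j$, we have $u_p(y_{j,p})-m(y_{j,p})\to0$, and the scaling \eqref{scaling} of $u_p$ around $y_{j,p}$ tends to $U$ in $C^2_{loc}(\R^2)$.
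\item[$(ii)$] $\frac{8\pi}{M_p}\sum_j m(y_{j,p})\,\delta_{y_{j,p}}\rightharpoonup\mu$.
\item[$(iii)$] $\beta_p=8\pi\sum_j u_p(y_{j,p})^2+O(k_p/p)$.
\item[$(iv)$] If $t=0$, then
\begin{equation}\label{defect}
8\pi e\,k_p-\beta_p=\big(16\pi e+o(1)\big)\frac{k_p\log p}{p}+\Big(64\pi^2e\int_\Omega|\nabla v|^2dx+o(1)\Big)\frac{k_p^2}{p}.
\end{equation}
\end{itemize}
\end{theorem}

This determines how far the two limits in \eqref{known} extend.

\begin{corollary}\label{cor}
Let $(u_p)$ satisfy \eqref{problem} and \eqref{unbounded}. Then $\|u_p\|_\infty\to\sqrt e$ if and only if $\beta_p=o(p)$. In that case the number $k_p$ of peaks satisfies $\beta_p/k_p\to8\pi e$, and
\[
\beta_p-8\pi e\,k_p\to0\quad\Longleftrightarrow\quad\beta_p=o(\sqrt p).
\]
\end{corollary}

If $\Omega$ has exactly one hole, the limit is explicit.

\begin{theorem}\label{thm:annulus}
Assume that there is a conformal map $\Phi$ of $\Omega$ onto $A_L=\{1<|z|<e^L\}$.
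\begin{itemize}
\item[$(i)$] In Theorem \ref{thm:main}, $v=\frac1{4\pi}\min\{\log|\Phi|,\,L-\log|\Phi|\}$ and $\cS=\Gamma=\{|\Phi|=e^{L/2}\}$.
\item[$(ii)$] Every family of solutions of \eqref{problem} satisfies
\[
\int_\Omega|\nabla u_p|^2dx=\frac{8\pi}{L}\,\|u_p\|_\infty^2\big(1-2\log\|u_p\|_\infty\big)+o(1).
\]
In particular $\limsup\beta_p/p\le 8\pi/L$.
\item[$(iii)$] Let $\Omega=A_L$. If $b_p\to+\infty$ and $\limsup b_p/p\le8\pi/L$, then there is a family of solutions with $\beta_p/b_p\to1$.
\end{itemize}
\end{theorem}

\begin{remark}
By $(ii)$ and $(iii)$, every number in $[1,\sqrt e]$ is the limit of $\|u_p\|_\infty$ for some family in $A_L$. So the inequality $m_i\ge\sqrt e$ of \cite{DIP} fails without a restriction on the energy. For $b_p=b\sqrt p$ with $b>0$, formula \eqref{defect} gives $8\pi e\,k_p-\beta_p\to Lb^2/(8\pi e)$. Hence energies of order $\sqrt p$ can approach any residue modulo $8\pi e$.

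We do not determine which $Q$ occur when $\Omega$ has several holes, whether $\cS\neq\Gamma$ can happen, or which values of $\tau$ occur when $m=1$.
\end{remark}

The main new tool is the estimate
\[
p\int_{B_r(x)}u_p^p\le C(1+M_pr)
\]
at all points and all scales (Proposition \ref{prop:growth}). It makes the mass locally bounded at the scale $1/M_p$. Below that scale we adapt the use of the Pohozaev identity in \cite[Section 4]{DIP}, and we compute the heights from Green's formula, as in \cite{DGIP}. The principle that many vortices in equilibrium produce a holomorphic quadratic differential comes from Ginzburg--Landau theory (Sandier and Serfaty \cite[Chapter 13]{SS}, Rodiac \cite{R}) and from the critical measures of Mart\'inez-Finkelshtein and Rakhmanov \cite{MR}. Results close to the local part of Proposition \ref{prop:v} appear in \cite{R,MR}. The proof of \eqref{stuart} imitates the classical linearization of the Liouville equation by the Schwarzian derivative; compare \cite{EGLX}.

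Section \ref{sec:prelim} collects the known facts that we use. In Section \ref{sec:curves} we prove the growth estimate and describe $v$. Sections \ref{sec:peaks} and \ref{sec:rows} treat the scales below $1/M_p$ and the scale $1/M_p$, respectively. Theorems \ref{thm:main} and \ref{thm:peaks} and Corollary \ref{cor} are proved in Section \ref{sec:conclusion}, and Theorem \ref{thm:annulus} in Section \ref{sec:annulus}.

\section{Preliminary results}\label{sec:prelim}

Throughout, $p$ is large and runs along a sequence, and $c,C$ are positive constants independent of $p$. Statements about sequences of points also apply to points defined only along a subsequence. We extend $u_p$ by zero outside $\Omega$ and set
\[
V_p:=pu_p,\qquad \rho_p:=pu_p^p,\qquad \sigma_p:=\frac{p^2}{p+1}u_p^{p+1},\qquad \nu_p:=\rho_p\,dx .
\]
Then $\rho_p,\sigma_p\in C^1_c(\R^2)$, $\nu_p(\Omega)=M_p$, and in $\Omega$
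\begin{equation}\label{basic}
-\Delta V_p=\rho_p,\qquad\nabla\sigma_p=\rho_p\nabla V_p,\qquad \nabla\rho_p=pu_p^{p-1}\nabla V_p .
\end{equation}
The Pohozaev identity in a ball $B_r\subset\Omega$ with outer normal $n$ reads
\begin{equation}\label{poho}
2\int_{B_r}\sigma_p\,dx=r\int_{\partial B_r}\Big(\sigma_p+(\partial_nV_p)^2-\frac12|\nabla V_p|^2\Big)ds .
\end{equation}

We shall use the Beurling transform
\[
\cB f(z)=-\frac1\pi\,\mathrm{p.v.}\!\int_{\R^2}\frac{f(y)}{(z-y)^2}\,dy ,
\]
for which we refer to \cite[Chapter 4]{AIM}. It commutes with translations and dilations. For $f\in C^1_c(\R^2)$ the function $\cB f$ is continuous, and
\begin{equation}\label{beurling}
\partial_{\bar z}\cB f=\partial_zf,\qquad \partial_z^2\Big(-\frac1{2\pi}\log|\cdot|*f\Big)=-\frac14\cB f .
\end{equation}
It is of weak type $(1,1)$. Thus, for $f\in L^1(\R^2)$, $\lambda>0$ and measurable $E$,
\begin{equation}\label{weak}
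|\{|\cB f|>\lambda\}|\le\frac C\lambda\|f\|_1,\qquad \int_E|\cB f|^{1/2}\le C|E|^{1/2}\|f\|_1^{1/2},
\end{equation}
where the second inequality (Kolmogorov's) follows by integrating the first.

By the theorem of Chen and Li \cite{CL}, the solutions of $-\Delta w=e^w$ in $\R^2$ with $\int e^w<\infty$ are the functions $U(\lambda(y-a))+2\log\lambda$, with $\lambda>0$ and $a\in\R^2$. In particular every entire solution has $\int e^w\in\{8\pi,+\infty\}$.

By \cite[Theorem 1.1 and Proposition 2.1]{KS}, all solutions of \eqref{problem} with $p\ge2$ satisfy
\begin{equation}\label{KS}
\|u_p\|_\infty\le C,\qquad M_p\le Cp .
\end{equation}
In particular $\sigma_p\le C\rho_p$. For each $\eta\in(0,1)$ we have
\begin{equation}\label{low}
\nu_p(\{u_p\le1-\eta\})\le p(1-\eta)^p|\Omega| .
\end{equation}
Since $\beta_p=\int u_p\,d\nu_p$, it follows that
\begin{equation}\label{comparable}
\tfrac12M_p-o(1)\le\beta_p\le CM_p .
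\end{equation}

\begin{lemma}\label{lem:boundary}
There is $d>0$ such that in $\Omega':=\{x\in\ov\Omega:\dist(x,\partial\Omega)<4d\}$, for $p$ large,
\[
u_p\le\tfrac12,\qquad|\nabla V_p|\le CM_p,\qquad \rho_p+|\nabla\sigma_p|\le1 .
\]
\end{lemma}

\begin{proof}
We use the following consequence of the moving plane method, due to \cite{DLN} and stated in this form in the proof of \cite[Proposition 2.1]{KS}. There are $\delta_0,\gamma_0>0$, depending only on $\Omega$, such that if $\dist(x,\partial\Omega)<2\delta_0$, then $u_p\ge u_p(x)$ on a subset of $\Omega$ of measure at least $\gamma_0$.

Green's formula gives $\int u_p\le C\int u_p^p=CM_p/p$. Hence $u_p+u_p^p\le CM_p/p$ within distance $2\delta_0$ of $\partial\Omega$. By elliptic estimates up to the boundary, $|\nabla u_p|\le CM_p/p\le C$ within distance $\delta_0$. This gives the first two bounds for $d$ small. The third follows from them and \eqref{basic}.
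\end{proof}

Given points $y_p\in\Omega$, we define
\begin{equation}\label{scaling}
m_p:=u_p(y_p),\qquad\eps_p:=(pm_p^{p-1})^{-1/2},\qquad w_p(y):=\frac p{m_p}\big(u_p(y_p+\eps_py)-m_p\big).
\end{equation}
Then $\eps_p^2\rho_p(y_p)=m_p$ and, where $y_p+\eps_py\in\Omega$,
\begin{equation}\label{eqw}
-\Delta w_p=\Big(1+\frac{w_p}p\Big)^p=\frac{\rho_p(y_p+\eps_py)}{\rho_p(y_p)}\le e^{w_p}.
\end{equation}

\begin{lemma}\label{lem:8pi}
Let $\ov{B_{r_p}(y_p)}\subset\Omega$ and $r_p^2\rho_p(y_p)\to+\infty$. Then $\liminf m_p\ge1$, and:
\begin{itemize}
\item[$(i)$] if $\rho_p\le4\rho_p(y_p)$ in $B_{r_p}(y_p)$, then along a subsequence $w_p\to w$ in $C^2_{loc}(\R^2)$, where $-\Delta w=e^w$, and $\nu_p(B_{R\eps_p}(y_p))=m_p\int_{B_R}e^w+o(1)$ for each $R>0$;
\item[$(ii)$] in any case, $\liminf\nu_p(B_{r_p}(y_p))\ge8\pi$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $pm_p^p\to+\infty$, we have $\liminf m_p\ge1$. Also $r_p/\eps_p\to+\infty$. In case $(i)$ we have $w_p(0)=0$, $w_p\le p(4^{1/p}-1)\le2$ and $|\Delta w_p|\le4$ in $B_{r_p/\eps_p}$. Harnack's inequality and elliptic estimates give the claim.

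For $(ii)$, let $y_p'$ maximize $(r_p-|y-y_p|)^2\rho_p(y)$ in $\ov{B_{r_p}(y_p)}$, and let $2r_p'=r_p-|y_p'-y_p|$. Then $(i)$ applies to $B_{r_p'}(y_p')\subset B_{r_p}(y_p)$, and $\int e^w\ge8\pi$.
\end{proof}

The argument of \cite{KS}, applied to a whole bubble, gives the optimal constant in \eqref{KS}.

\begin{lemma}\label{lem:sup}
$1\le\liminf\|u_p\|_\infty\le\limsup\|u_p\|_\infty\le\sqrt e$.
\end{lemma}

\begin{proof}
Let $y_p$ be a maximum point of $u_p$, and assume that $m_p\to\bar m$. Testing \eqref{problem} with the first eigenfunction gives $m_p^{p-1}\ge\lambda_1(\Omega)$. So $\bar m\ge1$, $y_p\notin\Omega'$, and Lemma \ref{lem:8pi}$(i)$ applies with $r_p=d$. The Green's function of $\Omega$ is positive and satisfies $G(y_p,x)\ge\frac1{2\pi}\log\frac d{|x-y_p|}$. Therefore
\[
pm_p=\int_\Omega G(y_p,x)\,d\nu_p(x)\ge\frac1{2\pi}\log\frac d{R\eps_p}\,\Big(m_p\int_{B_R}e^w+o(1)\Big).
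\]
We divide by $pm_p$, use $\frac1p\log\frac1{\eps_p}\to\frac12\log\bar m$, and then let $R\to\infty$. The result is $1\ge2\log\bar m$.
\end{proof}

\section{Concentration along curves}\label{sec:curves}

From here to the end of Section \ref{sec:conclusion} we assume \eqref{unbounded}. By \eqref{KS} and \eqref{comparable}, $M_p\to+\infty$ and we may suppose that $M_p/p\to t\in[0,+\infty)$.

\begin{lemma}\label{lem:h}
The function
\begin{equation}\label{h}
h_p:=(\partial_zV_p)^2+\tfrac12\cB\sigma_p
\end{equation}
is holomorphic in $\Omega$, and $|h_p|\le CM_p^2$.
\end{lemma}

\begin{proof}
By \eqref{basic}, $\partial_{\bar z}(\partial_zV_p)^2=-\frac12\rho_p\partial_zV_p=-\frac12\partial_z\sigma_p$. So $\partial_{\bar z}h_p=0$ by \eqref{beurling}.

Let $x\in\partial\Omega$. The kernel of $\cB$ has zero mean on circles and $|\nabla\sigma_p|\le1$ in $B_d(x)$. Hence $|\cB\sigma_p(x)|\le C+C\|\sigma_p\|_1\le CM_p$. Also $|\nabla V_p(x)|\le CM_p$. Since $h_p$ is continuous in $\ov\Omega$, the maximum principle gives the bound.
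\end{proof}

The identity \eqref{h} is quadratic in $\nabla V_p$ and only linear in $\sigma_p$. This leads to our main estimate.

\begin{proposition}\label{prop:growth}
For all $x\in\ov\Omega$ and $r>0$,
\begin{equation}\label{growth}
\nu_p(B_r(x))+\frac1r\int_{B_r(x)}|\nabla V_p|\le C(1+M_pr).
\end{equation}
\end{proposition}

\begin{proof}
Let
\[
\theta_p:=\sup_{x\in\ov\Omega,\ r>0}\frac{\nu_p(B_r(x))}{1+M_pr}\le M_p .
\]
Fix $x$ and $r$, and write $\sigma_p=\sigma'+\sigma''$, where $\sigma'$ is the restriction of $\sigma_p$ to $B_{2r}(x)$. Then $\|\sigma'\|_1\le C\theta_p(1+M_pr)$, and in $B_r(x)$
\begin{equation}\label{tail}
|\cB\sigma''|\le C\sum_{j\ge1}\frac{\nu_p(B_{2^{j+1}r}(x))}{(2^jr)^2}\le C\theta_p\frac{1+M_pr}{r^2}.
\end{equation}
By Lemma \ref{lem:h}, $|\nabla V_p|\le C(M_p+|\cB\sigma'|^{1/2}+|\cB\sigma''|^{1/2})$ a.e. Using \eqref{weak} for $\sigma'$, we get
\begin{equation}\label{gradtheta}
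\frac1r\int_{B_r(x)}|\nabla V_p|\le CM_pr+C\theta_p^{1/2}(1+M_pr)^{1/2}\le C(1+\theta_p^{1/2})(1+M_pr).
\end{equation}

We now bound $\nu_p(B_r(x))$ in three cases. If $B_{2r}(x)\subset\Omega$, we test $-\Delta V_p=\rho_p$ with a cut-off function and use \eqref{gradtheta}:
\[
\nu_p(B_r(x))\le\frac Cr\int_{B_{2r}(x)}|\nabla V_p|\le C(1+\theta_p^{1/2})(1+M_pr).
\]
If $B_{2r}(x)\not\subset\Omega$ and $r<d$, then $B_r(x)\cap\Omega\subset\Omega'$, so $\nu_p(B_r(x))\le\pi d^2$. If $r\ge d$, then $\nu_p(B_r(x))\le M_p\le M_pr/d$.

Altogether $\theta_p\le C(1+\theta_p^{1/2})$. Thus $\theta_p\le C$, and \eqref{gradtheta} completes the proof.
\end{proof}

The Green operator is compact from $L^1(\Omega)$ to $W_0^{1,q}(\Omega)$ for $q<2$. By this fact and Montel's theorem, along a sequence,
\begin{equation}\label{limits}
\frac{\nu_p}{M_p}\rightharpoonup\mu,\qquad\frac{V_p}{M_p}\to v\ \text{ in }W^{1,q}_0(\Omega),\qquad\frac{h_p}{M_p^2}\to Q\ \text{ locally uniformly in }\Omega .
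\end{equation}
Here $Q$ is bounded and holomorphic, and $-\Delta v=\mu$. By Lemma \ref{lem:boundary}, $\mu$ is a probability measure whose support $\Gamma$ does not meet $\Omega'$. Hence $v>0$ in $\Omega$, and $v$ is harmonic near $\partial\Omega$ and smooth up to it.

Since $\|\sigma_p\|_1/M_p^2\le C/M_p\to0$, \eqref{weak} shows that $\cB\sigma_p/M_p^2\to0$ in measure. Therefore
\begin{equation}\label{hopf}
(\partial_zv)^2=Q\quad\text{a.e. in }\Omega .
\end{equation}
In particular $|\nabla v|=2|Q|^{1/2}$, and $v$ is Lipschitz. By Hopf's lemma $Q\ne0$ near $\partial\Omega$, so the set $Z$ of zeros of $Q$ is finite.

Finally, $u_p\to tv$ in $L^1(\Omega)$ and $\int u_p^p\le C$, so $tv\le1$. The function $s(1-2\log s)$ decreases strictly from $1$ to $0$ on $[1,\sqrt e]$. Thus \eqref{height} defines a continuous function $m:\ov\Omega\to[1,\sqrt e]$, and $m>1$ exactly where $tv<1$.

\begin{proposition}\label{prop:v}
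Statement $(ii)$ of Theorem \ref{thm:main} holds, and $v$ attains its maximum only on $\Gamma$. Near each $x\in\Gamma\setminus Z$ there is a conformal coordinate $\omega$ in which $v=v(x)-|\operatorname{Im}\omega|$.
\end{proposition}

\begin{proof}
\emph{Local structure.} Let $x\in\Omega$, and let $n\ge0$ be the order of vanishing of $Q$ at $x$. The primitive $\omega=\int_x^z\sqrt{-4Q}$ has the form $(z-x)^{(n+2)/2}g(z)$, with $g$ holomorphic and $g(x)\ne0$. Hence $\omega=\pm\zeta^{(n+2)/2}$ for a conformal coordinate $\zeta$ centered at $x$.

The rays $\{\zeta^{n+2}\ge0\}$ divide a small disc $\{|\zeta|<r\}$ into $n+2$ sectors. A branch of $\omega$ maps each sector onto an upper half-disc. There \eqref{hopf} reads $(\partial_\omega v)^2=-\frac14$. Writing $\omega=\omega_1+i\omega_2$, this means
\[
\partial_{\omega_1}v=0,\qquad\partial_{\omega_2}v=\pm1\quad\text{a.e.}
\]
So $v$ depends only on $\omega_2$. Being superharmonic, it is concave in $\omega_2$, and so its slope changes at most once. After reducing $r$, we obtain in the $j$-th sector
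\begin{equation}\label{sectors}
v=v(x)+s_j|\operatorname{Im}\omega|,\qquad s_j\in\{-1,1\}.
\end{equation}

On the ray between two sectors with signs $s$ and $s'$, we have $\mu=-(s+s')|d\omega|$. There is no atom at $x$, because $v$ is Lipschitz. Since $\mu\ge0$, near $x$ the set $\Gamma$ is the union of the rays with $s=s'=-1$. On them $\mu=2|d\omega|=4|Q|^{1/2}|dz|$, $v=v(x)$, and $4Q\,dz^2=-d\omega^2\le0$. By compactness, $\Gamma$ is a finite union of analytic arcs and has finitely many components. The case $n=0$ gives the last assertion of the proposition.

\emph{The maximum set.} At a maximum point of $v$ all $s_j$ equal $-1$. Thus $\{v=\max v\}$ is a finite graph contained in $\Gamma$, all of whose vertices have degree at least $2$. It therefore contains a Jordan curve. If the interior of this curve were contained in $\Omega$, then $v$ would be constant there by the minimum principle. This is impossible because $Z$ is finite.

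\emph{The distance formula.} Let $d_Q$ be the distance induced by $2|Q|^{1/2}|dz|$. From $|\nabla v|=2|Q|^{1/2}$ we get $v\le d_Q(\cdot,\partial\Omega)$. Given $x\in\Omega$, let $y$ minimize $v$ on the compact set
\[
E=\{y\in\ov\Omega:\ d_Q(x,y)\le v(x)-v(y)\}\ni x .
\]
Suppose that $y\in\Omega$. As $\mu\ge0$, some sector at $y$ has sign $-1$. Moving in it along $\omega_1=0$, we find $y'$ with $v(y')<v(y)$ and $d_Q(y,y')\le v(y)-v(y')$. Then $y'\in E$, a contradiction. So $y\in\partial\Omega$, and $d_Q(x,\partial\Omega)\le v(x)$.
\end{proof}

\section{Scaling around the peaks}\label{sec:peaks}

We first show that a ball of radius $o(1/M_p)$ cannot contain two bubbles.

\begin{lemma}\label{lem:small}
If $x_p\in\Omega\setminus\Omega'$, $r_p>0$ and $M_pr_p\to0$, then $\limsup\nu_p(B_{r_p}(x_p))\le8\pi\sqrt e$.
\end{lemma}

\begin{proof}
It suffices to prove the bound along a subsequence of any given sequence. Choose integers $n=n_p\to\infty$ with $n^{2n}r_p\le1/M_p$. By \eqref{growth}, one of the $n$ annuli $\{n^{2j}r_p\le|x-x_p|<n^{2j+2}r_p\}$, $0\le j<n$, has $\nu_p$-measure at most $C/n$. For this $j$ let $s_p=n^{2j+1}r_p$. Then $s_p\ge r_p$, $M_ps_p\to0$, and
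\begin{equation}\label{gap}
\nu_p\big(B_{ns_p}(x_p)\setminus B_{s_p/n}(x_p)\big)\to0 .
\end{equation}
We may assume that $\nu_p(B_{s_p}(x_p))\to\gamma<\infty$.

Let $W_p(y)$ be $V_p(x_p+s_py)$ minus its mean on $B_1$. By \eqref{growth},
\[
\int_{B_R}|\nabla W_p|\le CR(1+RM_ps_p).
\]
By \eqref{gap} and Lemma \ref{lem:8pi}$(ii)$, $\Delta W_p$ is locally bounded in $\R^2\setminus\{0\}$. So along a subsequence $W_p\to W$ in $L^1_{loc}(\R^2)$ and in $C^1_{loc}(\R^2\setminus\{0\})$, with $-\Delta W=\gamma\delta_0$. The entire harmonic function $H=W+\frac\gamma{2\pi}\log|y|$ satisfies $\int_{B_R}|\nabla H|\le CR$ for all $R$. Hence it is constant.

By \eqref{gap} there is $r\in[s_p,2s_p]$ with $r\int_{\partial B_r(x_p)}\sigma_p\to0$. Then \eqref{poho} in $B_r(x_p)$ and Lemma \ref{lem:sup} give
\[
\frac{\gamma^2}{4\pi}=\lim\, 2\int_{B_r(x_p)}\sigma_p\le2\sqrt e\,\gamma .\qedhere
\]
\end{proof}

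\begin{lemma}\label{lem:two}
There are $c_0,\Lambda>0$ such that, with $\ell_p:=c_0/M_p$ and for $p$ large,
\begin{equation}\label{two}
|x-x'|^2\min\{\rho_p(x),\rho_p(x')\}\le\Lambda\qquad\text{whenever }|x-x'|\le4\ell_p .
\end{equation}
\end{lemma}

\begin{proof}
Otherwise, along a subsequence, there are points $x_p,x_p'$ at distance $r_p=o(1/M_p)$ such that $r_p^2\rho_p(x_p)$ and $r_p^2\rho_p(x_p')$ both diverge. They lie in $\Omega\setminus\Omega'$. Applying Lemma \ref{lem:8pi}$(ii)$ to the two disjoint balls of radius $r_p/2$ around them, we get $\liminf\nu_p(B_{2r_p}(x_p))\ge16\pi$. This contradicts Lemma \ref{lem:small}, because $\sqrt e<2$.
\end{proof}

Let $\ov V_p(x)$ be the mean of $V_p$ on $B_{\ell_p}(x)$. By \eqref{growth}, $|\nabla\ov V_p|\le CM_p$ in $\ov\Omega$. Since $\ov V_p/M_p\to v$ in $L^1(\Omega)$, we obtain
\begin{equation}\label{mean}
\ov V_p/M_p\to v\quad\text{and}\quad\ov V_p/p\to tv\qquad\text{uniformly in }\ov\Omega .
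\end{equation}
If $B_{\ell_p}(x)\subset\Omega$, averaging Green's formula over concentric balls gives
\begin{equation}\label{green}
V_p(x)=\ov V_p(x)+\int_{B_{\ell_p}(x)}K\Big(\frac{|y-x|}{\ell_p}\Big)\rho_p(y)\,dy,\qquad K(s)=\frac1{2\pi}\log\frac1s-\frac{1-s^2}{4\pi}.
\end{equation}

We say that a sequence of points $(y_p)$ is a \emph{spike} if
\[
u_p(y_p)=\max_{\ov{B_{3\ell_p}(y_p)}}u_p\qquad\text{and}\qquad\rho_p(y_p)/M_p^2\to+\infty .
\]

\begin{lemma}\label{lem:alternative}
Let $x_p\in\Omega\setminus\Omega'$ and $T_p:=M_p^{-2}\max_{\ov{B_{\ell_p}(x_p)}}\rho_p$.
\begin{itemize}
\item[$(i)$] If $T_p$ is bounded, then $u_p(x_p)-tv(x_p)\to0$.
\item[$(ii)$] If $\rho_p(x_p)/M_p^2\to+\infty$, there is a spike $(y_p)$ with $|y_p-x_p|=o(\ell_p)$.
\item[$(iii)$] If $T_p\to+\infty$, there is a spike $(y_p)$ with $|y_p-x_p|\le2\ell_p$. In particular $u_p(x_p)\le u_p(y_p)$.
\end{itemize}
\end{lemma}

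\begin{proof}
In case $(i)$ the integral in \eqref{green} is bounded, and we use \eqref{mean}. In case $(ii)$ let $y_p$ maximize $u_p$ on $\ov{B_{4\ell_p}(x_p)}$. By \eqref{two}, $|y_p-x_p|^2\le\Lambda/\rho_p(x_p)=o(\ell_p^2)$, so $(y_p)$ is a spike. For $(iii)$, apply $(ii)$ to a maximum point of $\rho_p$ in $\ov{B_{\ell_p}(x_p)}$.
\end{proof}

\begin{proposition}\label{prop:spike}
Let $(y_p)$ be a spike, let $m_p,\eps_p,w_p$ be as in \eqref{scaling}, and let $\gamma_p:=\nu_p(B_{\ell_p}(y_p))$. Then $\eps_p=o(\ell_p)$ and the following hold, with constants that may depend on the spike.
\begin{itemize}
\item[$(i)$] $w_p\to U$ in $C^2_{loc}(\R^2)$, and
\begin{equation}\label{decay}
\rho_p(x)\le\frac{C\eps_p}{|x-y_p|^3}\ \text{ for }0<|x-y_p|\le2\ell_p,\qquad\int_{B_{\ell_p}(y_p)}|u_p-m_p|\,d\nu_p\le\frac Cp .
\end{equation}
\item[$(ii)$] For some $c>0$, the only critical point of $u_p$ in $B_{c\ell_p}(y_p)$ is $y_p$.
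\item[$(iii)$] $\gamma_p=8\pi m_p+O\big(1/p+\sqrt{\eps_p/\ell_p}\big)$.
\item[$(iv)$] $pm_p=\ov V_p(y_p)+\frac{\gamma_p}{2\pi}\log\frac{\ell_p}{\eps_p}+O(1)$, and $m_p-m(y_p)\to0$.
\end{itemize}
\end{proposition}

\begin{proof}
We translate $y_p$ to the origin and write $\ell,\eps$ for $\ell_p,\eps_p$. Since $\eps^2=m_p/\rho_p(y_p)$, we have $\eps=o(\ell)$.

$(i)$ Lemma \ref{lem:8pi}$(i)$ applies in $B_\ell$. Any limit $w$ satisfies $w\le w(0)=0$, and $\int e^w<\infty$ by \eqref{growth}. Hence $w=U$.

By \eqref{two}, $\rho_p(x)\le\Lambda|x|^{-2}$ in $B_{3\ell}$. For $0<r=|x|\le2\ell$, the interior gradient estimate and \eqref{growth} give
\[
|\nabla V_p(x)|\le\frac C{r^2}\int_{B_{r/2}(x)}|\nabla V_p|+Cr\sup_{B_{r/2}(x)}\rho_p\le\frac Cr .
\]
So $w_p$ has bounded oscillation on the circles $|y|=s\le2\ell/\eps$. Let $\hat w_p(s)$ be its mean on such a circle, and fix $R$ with $\int_{B_R}e^U>7\pi$. For $R\le s\le2\ell/\eps$ and $p$ large,
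\[
-2\pi s\,\hat w_p'(s)=\int_{B_s}\Big(1+\frac{w_p}p\Big)^p\ge7\pi .
\]
Therefore
\begin{equation}\label{72}
e^{w_p(y)}\le C(1+|y|)^{-7/2}\qquad\text{for }|y|\le2\ell/\eps .
\end{equation}
With \eqref{eqw} this gives the first bound in \eqref{decay}. The second follows from $u_p-m_p=m_pw_p/p$ and $|w_p|e^{w_p}\le Ce^{6w_p/7}\le C(1+|y|)^{-3}$. From \eqref{72} we also get
\begin{equation}\label{moments}
\int_{B_\ell}\Big(\frac{|x|}\eps+\Big|\log\frac{|x|}\eps\Big|\Big)d\nu_p\le C .
\end{equation}

$(ii)$ Let $N_p(x)=-\frac1{2\pi}\int_{B_\ell}\log|x-y|\,d\nu_p(y)$. The function $V_p-N_p$ is harmonic in $B_\ell$, and $\int_{B_\ell}|\nabla(V_p-N_p)|\le C\ell$ by \eqref{growth}. Hence $|\nabla(V_p-N_p)|\le C/\ell$ in $B_{\ell/2}$. Moreover
\[
\Big|\nabla N_p(x)+\frac{\gamma_p}{2\pi}\frac x{|x|^2}\Big|\le\frac1{2\pi}\int_{B_\ell}\frac{|y|}{|x|\,|x-y|}\,d\nu_p(y)\le\frac{C\eps}{|x|^2}.
\]
Here we used \eqref{moments} where $|x-y|\ge|x|/2$, and \eqref{decay} elsewhere. Thus
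\begin{equation}\label{gradient}
\Big||x|\nabla V_p(x)+\frac{\gamma_p}{2\pi}\frac x{|x|}\Big|\le C\Big(\frac{|x|}\ell+\frac\eps{|x|}\Big)\qquad\text{for }0<|x|\le\frac\ell2 .
\end{equation}
As $4\pi\le\gamma_p\le C$, there are no critical points with $R'\eps\le|x|\le c\ell$, provided $R'$ is large and $c$ is small. In $B_{R'\eps}$ the origin is the only one. Indeed $w_p\to U$ in $C^2_{loc}$, and the only critical point of $U$ is nondegenerate.

$(iii)$ We apply \eqref{poho} with $r=\sqrt{\eps\ell}$. By \eqref{decay}, both $r\int_{\partial B_r}\sigma_p$ and $\int_{B_\ell\setminus B_r}\sigma_p$ are $O(\eps/r)$. So \eqref{gradient} yields
\[
2\int_{B_\ell}\sigma_p=\frac{\gamma_p^2}{4\pi}+O\big(\sqrt{\eps/\ell}\big).
\]
By \eqref{decay} the left-hand side is $2m_p\gamma_p+O(1/p)$. We divide by $\gamma_p$.

$(iv)$ The formula follows from \eqref{green} and \eqref{moments}. We have
\begin{equation}\label{logratio}
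\log\frac\ell\eps=\frac p2\log m_p+\frac12\log p-\log M_p+O(1).
\end{equation}
Dividing the formula by $p$ and using $(iii)$ and \eqref{mean}, we find $m_p(1-2\log m_p)=tv(y_p)+o(1)$. All limit points of $m_p$ lie in $[1,\sqrt e]$, so $m_p-m(y_p)\to0$.
\end{proof}

\begin{proposition}\label{prop:peaks}
Let $D\subset\ov\Omega$ be a compact set on which $tv<1$.
\begin{itemize}
\item[$(i)$] If $x_p\in D$ and $\liminf u_p(x_p)\ge1$, there is a spike $(y_p)$, consisting of peaks, such that $|x_p-y_p|=o(\ell_p)$ and $\eps_p\le e^{-cp}$.
\item[$(ii)$] Every sequence of peaks $y_p\in D$ is a spike, and $\gamma_p=8\pi m_p+O(1/p)$.
\item[$(iii)$] For $p$ large, each peak in $D$ is at distance greater than $2\ell_p$ from every other peak.
\end{itemize}
\end{proposition}

\begin{proof}
$(i)$ Case $(i)$ of Lemma \ref{lem:alternative} cannot occur along any subsequence. So there is a spike with $|x_p-y_p|\le2\ell_p$. By Proposition \ref{prop:spike}$(iv)$, $\liminf m_p\ge\min_Dm>1$. Hence $y_p$ is a peak and $\eps_p\le e^{-cp}$. Since $\rho_p(x_p)\ge e^{-o(p)}$, \eqref{decay} shows that $|x_p-y_p|$ is exponentially small, whereas $\ell_p\ge c/p$.

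$(ii)$ If the points $x_p$ in $(i)$ are peaks, then $x_p=y_p$ by Proposition \ref{prop:spike}$(ii)$. The estimate for $\gamma_p$ is Proposition \ref{prop:spike}$(iii)$.

$(iii)$ Let $y_p\in D$ and $y_p'$ be peaks with $|y_p-y_p'|\le2\ell_p$. As $\rho_p(y_p')\ge p$, \eqref{decay} gives $|y_p-y_p'|=o(\ell_p)$. So $y_p'=y_p$ for $p$ large.
\end{proof}

\begin{remark}\label{rem:uniform}
The limits and error terms in Propositions \ref{prop:spike} and \ref{prop:peaks} are uniform over all the peaks in $D$. Indeed, a sequence of peaks along which one of them failed would be a spike.
\end{remark}

\section{Scaling along the concentration set}\label{sec:rows}

We now classify the limits at the scale $1/M_p$.

\begin{proposition}\label{prop:profile}
Let $x_p\to x\in\Omega\setminus Z$. Write $m=m(x)$ and $\kappa=|Q(x)|^{1/2}/m$, and let $\xi$ be a unit complex number with $Q(x)\xi^2<0$. Set
\[
W_p(y):=V_p\Big(x_p+\frac{\xi y}{M_p}\Big)-\ov V_p(x_p).
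\]
Along a subsequence $W_p\to W$ in $L^1_{loc}(\R^2)$, where, up to an additive constant and a translation, either
\begin{itemize}
\item[$(a)$] $W=\pm2m\kappa y_2$, or
\item[$(b)$] $W=-2m\log(\cosh\kappa y_2-\tau\cos\kappa y_1)$ with $\tau\in[0,1]$, and $\tau=1$ if $m>1$.
\end{itemize}
The convergence holds in $C^2_{loc}(\R^2\setminus Y)$, where $Y$ is the set of singular points of $W$. Moreover $Y$ is the set of finite limits of $M_p(y_p-x_p)/\xi$, where $(y_p)$ ranges over the spikes defined along this subsequence.
\end{proposition}

\begin{proof}
After a rotation we may assume that $\xi=1$, so that $Q(x)=-m^2\kappa^2$. For a function $f$ we write $\tilde f(y)=M_p^{-2}f(x_p+y/M_p)$. Thus $-\Delta W_p=\tilde\rho_p$.

\emph{Step 1: compactness.} By \eqref{growth}, $W_p$ is bounded in $W^{1,1}_{loc}(\R^2)$ and
\begin{equation}\label{tildegrowth}
\int_{B_R}\tilde\rho_p\le C(1+R)\qquad\text{for all }R>0 .
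\end{equation}
Along a subsequence, $W_p\to W$ in $L^1_{loc}$ and $\tilde\rho_p\,dy\rightharpoonup\nu=-\Delta W$. Let $Y$ be the locally finite set $\{a:\nu(\{a\})\ge8\pi\}$.

By Lemma \ref{lem:8pi}$(ii)$, $\tilde\rho_p$ is locally bounded outside $Y$. Hence so are $W_p$ and $\nabla W_p$. So is $\nabla\tilde\rho_p$, by \eqref{basic} and the inequality $pu_p^{p-1}\le2\rho_p+1$. Therefore $W_p\to W$ in $C^2_{loc}(\R^2\setminus Y)$.

If $a\in Y$, there are $a_p\to a$ with $\tilde\rho_p(a_p)\to+\infty$. Lemma \ref{lem:alternative}$(ii)$ then gives a spike with $M_p(y_p-x_p)\to a$. Conversely, if a spike satisfies $M_p(y_p-x_p)\to a$, then Proposition \ref{prop:spike} gives $\nu=8\pi m\,\delta_a$ near $a$. So $a\in Y$, and
\begin{equation}\label{pole}
W+4m\log|y-a|\quad\text{is harmonic near }a .
\end{equation}
This proves the assertions on $Y$.

\emph{Step 2: an equation for $W$.} We claim that
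\[
f_p:=\tilde\sigma_p-m\tilde\rho_p=\Big(\frac p{p+1}u_p\Big(x_p+\frac y{M_p}\Big)-m\Big)\tilde\rho_p\to0\qquad\text{in }L^1_{loc}(\R^2).
\]
Near a point of $Y$ this follows from \eqref{decay} and $m_p\to m$. On compact subsets of $\R^2\setminus Y$, \eqref{mean} gives
\[
u_p(x_p+y/M_p)=\frac{\ov V_p(x_p)+W_p(y)}p\to tv(x)\quad\text{uniformly}.
\]
If $m=1$, this limit equals $m$. If $m>1$, it is less than $1$, so $\tilde\rho_p\to0$ on these sets and $W$ is harmonic outside $Y$. The claim follows in both cases.

By \eqref{tildegrowth} and the computation in \eqref{tail}, the part of $f_p$ outside $B_{2R}$ contributes at most $C/R$ to $\cB f_p$ in $B_R$, for $R\ge1$. By \eqref{weak}, the contribution of the part inside $B_{2R}$ tends to zero in measure. Hence $\cB f_p\to0$ locally in measure.

Let $H$ be the regular part of the Green's function of $\Omega$. By \eqref{beurling},
\[
g_p:=\partial_z^2V_p+\frac14\cB\rho_p=\int_\Omega\partial_z^2H(\cdot,y)\,d\nu_p(y)=O(M_p)
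\]
locally uniformly in $\Omega$. Combining this with \eqref{h} and scaling, we obtain
\[
(\partial_zW_p)^2-2m\,\partial_z^2W_p=\tilde h_p-2m\,\tilde g_p-\tfrac12\cB f_p .
\]
The right-hand side tends to $Q(x)$ locally in measure. Therefore
\begin{equation}\label{riccati}
(\partial_zW)^2-2m\,\partial_z^2W=-m^2\kappa^2\qquad\text{in }\R^2\setminus Y .
\end{equation}

\emph{Step 3: integration.} Let $\psi=e^{-W/(2m)}$. By \eqref{pole}, near $a\in Y$ the function $\psi$ is $|y-a|^2$ times a smooth positive function. So $\psi\in C^2(\R^2)$, $\psi\ge0$, and $\psi$ vanishes exactly on $Y$. Equation \eqref{riccati} becomes $4\partial_z^2\psi=-\kappa^2\psi$, that is,
\[
\partial_{12}\psi=0,\qquad\partial_{11}\psi-\partial_{22}\psi=-\kappa^2\psi\qquad\text{in }\R^2 .
\]
By the first equation, $\psi$ is the sum of a function of $y_1$ and a function of $y_2$. The second then gives
\[
\psi=a_+e^{\kappa y_2}+a_-e^{-\kappa y_2}-a_0\cos\kappa(y_1-b),\qquad a_0\ge0 .
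\]
Since $\psi\ge0$, we have $a_\pm\ge0$ and $a_0\le2\sqrt{a_+a_-}$. If $a_+a_-=0$ we get $(a)$. Otherwise we get $(b)$, with $\tau=a_0/(2\sqrt{a_+a_-})$. For $\tau<1$ the set $Y$ is empty and $W$ attains a maximum, so $W$ is not harmonic. By Step 2 this is possible only if $m=1$.
\end{proof}

We pass to a last subsequence, along which $\|u_p\|_{L^\infty(B_\delta(x))}$ converges for every $x\in Z$ and every rational $\delta>0$. The concentration set is
\[
\cS:=\Big\{x\in\ov\Omega:\ \limsup_{p\to+\infty}\|u_p\|_{L^\infty(B_\delta(x))}\ge1\ \text{ for all }\delta>0\Big\}\subset\Omega\setminus\Omega' .
\]

\begin{proposition}\label{prop:S}
We have $\Gamma\subset\cS\subset\Gamma\cup Z$. Moreover $\liminf\|u_p\|_{L^\infty(B_\delta(x))}\ge1$ for all $x\in\cS$ and $\delta>0$.
\end{proposition}

\begin{proof}
If $x\in\Gamma$, then $\nu_p(B_\delta(x))\to+\infty$, and \eqref{low} gives the bound on the lower limit. For $x\in\cS\cap Z$ this bound follows from the choice of the subsequence. It remains to exclude a point $x_0\in\cS\setminus(\Gamma\cup Z)$. The idea is that one peak near $x_0$ would generate a whole row.

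Choose $D=\ov{B_{2\delta}(x_0)}\subset\Omega\setminus(\Gamma\cup Z)$ so small that there is a continuous unit field $\xi$ on $D$ with $Q\xi^2<0$ and $\langle\xi(x),\xi(x_0)\rangle\ge\frac12$. By Proposition \ref{prop:v}, $v<\max v$ on $D$, so $tv<1$ there. Let $\kappa_1,\kappa_2>0$ be the minimum and the maximum of $\kappa=|Q|^{1/2}/m$ on $D$.

We claim that, for $p$ large, to each peak $y\in D$ there corresponds a peak $y'$ with
\begin{equation}\label{next}
|y'-y|\le\frac{4\pi}{\kappa_1M_p},\qquad\langle y'-y,\xi(x_0)\rangle\ge\frac{\pi}{2\kappa_2M_p}.
\end{equation}
Suppose that this fails for peaks $y_p\to x\in D$. By Proposition \ref{prop:peaks}, $(y_p)$ is a spike. We apply Proposition \ref{prop:profile} with $x_p=y_p$. Then $0\in Y$, so we are in case $(b)$ with $\tau=1$ and $Y=\frac{2\pi}{\kappa(x)}\mathbb Z$. Hence there is a spike $(y_p')$ with
\[
M_p(y_p'-y_p)\to2\pi\xi(x)/\kappa(x).
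\]
Since $u_p(y_p')\to m(x)>1$, the points $y_p'$ are peaks. They satisfy \eqref{next}, and this contradiction proves the claim.

As $x_0\in\cS$, Proposition \ref{prop:peaks}$(i)$ provides a peak in $B_\delta(x_0)$ along a subsequence. Iterating \eqref{next}, we find at least $cM_p$ distinct peaks in $B_{3\delta/2}(x_0)$. By Proposition \ref{prop:peaks} and Remark \ref{rem:uniform}, the balls of radius $\ell_p$ around them are disjoint, and each has $\nu_p$-measure at least $4\pi$. Thus $\mu(D)\ge\limsup\nu_p(D)/M_p>0$, although $D\cap\Gamma=\emptyset$.
\end{proof}

\section{Conclusion of the proofs of Theorems \ref{thm:main} and \ref{thm:peaks}}\label{sec:conclusion}

By Propositions \ref{prop:v} and \ref{prop:S}, the compact set $\cS$ has finitely many components, and $v$ is constant on each of them.

\begin{proposition}\label{prop:heights}
If $x\in\cS$ and $\delta>0$ is small, then $\|u_p\|_{L^\infty(B_\delta(x))}\to m(x)$. Consequently $\|u_p\|_\infty\to\max_\cS m$.
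\end{proposition}

\begin{proof}
Let $\ov{B_\delta(x)}\subset\Omega$ meet only one component of $\cS$. For $\delta'\in\{\delta/2,\delta\}$, let $x_p$ maximize $u_p$ on $\ov{B_{\delta'}(x)}$. By Proposition \ref{prop:S}, $\liminf u_p(x_p)\ge1$. So the limit points of $x_p$ lie in $\cS$, and $v(x_p)\to v(x)$.

By Lemma \ref{lem:alternative} and Proposition \ref{prop:spike}$(iv)$, every subsequence has a further subsequence along which one of the following holds:
\begin{itemize}
\item $u_p(x_p)\to tv(x)$, which forces $tv(x)=1=m(x)$;
\item there is a spike with $|y_p-x_p|\le2\ell_p$ and $u_p(x_p)\le u_p(y_p)\to m(x)$.
\end{itemize}
The choice $\delta'=\delta$ gives $\limsup\|u_p\|_{L^\infty(B_\delta(x))}\le m(x)$. The choice $\delta'=\delta/2$ gives $\liminf\|u_p\|_{L^\infty(B_\delta(x))}\ge m(x)$. The last assertion follows by compactness and the definition of $\cS$.
\end{proof}

\begin{proposition}\label{prop:energy}
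$\int_\Omega|u_p-m|\,d\nu_p=o(M_p)$.
\end{proposition}

\begin{proof}
The set $\Gamma_1=\{tv=1\}$ is a union of components of $\Gamma$. Let $O\Subset\Omega$ be an open neighborhood of $\Gamma_1$ with $\ov O\cap\cS=\Gamma_1$, where $O=\emptyset$ if $\Gamma_1=\emptyset$. By Proposition \ref{prop:heights}, $u_p\le1+o(1)$ uniformly in $O$. With \eqref{low} this gives $\int_O|u_p-1|\,d\nu_p=o(M_p)$. Also $\int_O|m-1|\,d\nu_p=o(M_p)$, by \eqref{limits} and because $m=1$ on $\Gamma\cap\ov O$.

On $D=\ov\Omega\setminus O$ we have $tv<1$. By Proposition \ref{prop:peaks}, $D$ contains finitely many peaks $y_{j,p}$, and the balls $B_{j,p}=B_{\ell_p}(y_{j,p})$ are disjoint. Peaks accumulate only on $\cS$. So these balls lie in $D$, while the peaks in $O$ stay at a positive distance from $D$.

By Proposition \ref{prop:peaks}$(i)$, there is then $\eta>0$ such that $u_p\le1-\eta$ in $D\setminus\bigcup_jB_{j,p}$ for $p$ large. Let $m_{j,p}=u_p(y_{j,p})$. From \eqref{low} and Remark \ref{rem:uniform} we obtain, uniformly in $j$,
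\begin{equation}\label{decomposition}
\begin{gathered}
\nu_p\Big(D\setminus\bigcup_jB_{j,p}\Big)\le e^{-cp},\qquad \nu_p(B_{j,p})=8\pi m_{j,p}+O(1/p),\\
\int_{B_{j,p}}|u_p-m_{j,p}|\,d\nu_p=O(1/p),\qquad m_{j,p}-m(y_{j,p})\to0 .
\end{gathered}
\end{equation}
In particular there are $O(M_p)$ balls. Since $m$ is uniformly continuous, each contributes $o(1)$ to $\int_D|u_p-m|\,d\nu_p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The objects $t,v,\mu,Q$ were constructed in Section \ref{sec:curves}, and the inclusions for $\cS$ are in Proposition \ref{prop:S}.

Each point of $\ov\Omega\setminus\cS$ has a neighborhood in which $u_p\le1-\eta$ for some $\eta>0$ and all large $p$. There $\rho_p$ and $pu_p^{p-1}$ tend to zero uniformly. By \eqref{basic}, \eqref{limits} and elliptic estimates, $V_p/M_p\to v$ in a smaller neighborhood, first in $C^1$ and then in $C^2$. This is $(i)$.

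Statement $(ii)$ is Proposition \ref{prop:v}. Statement $(iii)$ is Proposition \ref{prop:heights}, together with the bound $tv\le1$ from Section \ref{sec:curves}. Since $\beta_p=\int u_p\,d\nu_p$, statement $(iv)$ follows from Proposition \ref{prop:energy} and \eqref{limits}.

For $(v)$, note that $Q(x)\xi^2<0$. By Proposition \ref{prop:v}, for small $s\ne0$ the point $x+i\xi s$ lies outside $\cS$, and $\frac d{ds}v(x+i\xi s)$ has the sign of $-s$. By $(i)$ there are $s_p\to0$ at which $\frac d{ds}V_p(x+i\xi s)$ vanishes. We apply Proposition \ref{prop:profile} with $x_p=x+i\xi s_p$. Since $\partial_2W_p(0)=0$, case $(a)$ is impossible. Moving $x_p$ by $O(1/M_p)$ removes the translation in case $(b)$, and we obtain \eqref{stuart}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:peaks}]
Now Proposition \ref{prop:peaks}, Remark \ref{rem:uniform} and \eqref{decomposition} hold with $D=\ov\Omega$. This gives $(i)$. Statements $(ii)$ and $(iii)$ follow from \eqref{decomposition} and \eqref{limits}.

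Let $t=0$, so that $m\equiv\sqrt e$. By $(ii)$,
\begin{equation}\label{count}
M_p=(8\pi\sqrt e+o(1))k_p,\qquad\frac1{k_p}\sum_jv(y_{j,p})\to\int v\,d\mu=\int_\Omega|\nabla v|^2dx .
\end{equation}
In Proposition \ref{prop:spike}$(iv)$ we may replace $\gamma_p$ by $8\pi m_{j,p}$, because their difference is $O(1/p)$ and the logarithm is $O(p)$. Using \eqref{mean}, \eqref{logratio} and $\log M_p=o(M_p)$, we get, uniformly in $j$,
\[
p\,m_{j,p}=M_p\big(v(y_{j,p})+o(1)\big)+2m_{j,p}\big(p\log m_{j,p}+\log p\big).
\]
We divide by $p\,m_{j,p}$ and exponentiate. By \eqref{count}, and since $k_p/p\to0$,
\[
m_{j,p}^2=e\,p^{-2/p}\Big(1-\big(8\pi v(y_{j,p})+o(1)\big)\frac{k_p}p\Big).
\]
We insert this in $(iii)$, where the error is $o(k_p^2/p)$ because $k_p\to\infty$. The result is
\[
\beta_p=8\pi e\,k_p\,p^{-2/p}\Big(1-\Big(8\pi\int_\Omega|\nabla v|^2dx+o(1)\Big)\frac{k_p}p\Big).
\]
Since $1-p^{-2/p}=(2+o(1))\frac{\log p}p$, this gives \eqref{defect}.
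\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
It is enough to argue along sequences as in Theorem \ref{thm:main}. By \eqref{comparable}, $\beta_p=o(p)$ if and only if $t=0$. Since $v>0$ on $\cS$, this is equivalent to $\max_\cS m=\sqrt e$, and Proposition \ref{prop:heights} gives the first claim.

If $t=0$, then \eqref{defect} gives $\beta_p/k_p\to8\pi e$. Both terms on the right of \eqref{defect} are positive, and their sum tends to zero if and only if $k_p=o(\sqrt p)$.
\end{proof}

\section{Doubly connected domains}\label{sec:annulus}

\begin{proof}[Proof of Theorem \ref{thm:annulus}]
$(i)$ Since $\Omega$ is smooth, $\Phi$ extends to a diffeomorphism of the closures. Let $\hat v=v\circ\Phi^{-1}$. In polar coordinates $2z\partial_z\hat v=r\partial_r\hat v-i\partial_\theta\hat v$. By \eqref{hopf}, the square of this function is holomorphic in $A_L$. It is continuous up to $\partial A_L$, where it is real and positive. So it is a constant $a^2$, with $a>0$, and $Z=\emptyset$.

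It follows that $\hat v$ is radial with $r\partial_r\hat v=\pm a$. Being superharmonic, it is concave in $\log r$. Hence $\hat v=a\min\{\log r,L-\log r\}$, and $\mu(\Omega)=1$ gives $a=1/(4\pi)$. In particular $v=L/(8\pi)$ on $\Gamma$, and $\int|\nabla v|^2=L/(8\pi)$.

$(ii)$ We argue along sequences. If $\beta_p$ is bounded, both sides tend to zero by \eqref{known}. If $\beta_p\to+\infty$, then Theorem \ref{thm:main} and $(i)$ give
\[
\|u_p\|_\infty\to\bar m,\qquad\bar m(1-2\log\bar m)=\frac{tL}{8\pi},\qquad\frac{\beta_p}p\to t\bar m .
\]
The formula follows. The function $s^2(1-2\log s)$ decreases strictly from $1$ to $0$ on $[1,\sqrt e]$, which gives the bound on $\beta_p/p$.

$(iii)$ As in Coffman \cite{C}, we minimize among functions invariant under the rotation by $2\pi/k$. For an integer $k\ge1$ let
\[
S_{k,p}:=\min\Big\{\int_{A_L}\Big(f_r^2+\frac{k^2}{r^2}f_\theta^2\Big)dx:\ f\in H^1_0(A_L),\ \|f\|_{p+1}=1\Big\}.
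\]
If $f\ge0$ is a minimizer, then $f(r,k\theta)$ minimizes the Sobolev quotient among invariant functions. By symmetric criticality, $u_p=S_{k,p}^{1/(p-1)}f(r,k\theta)$ solves \eqref{problem}, and
\[
\beta_p=p\,S_{k,p}^{(p+1)/(p-1)} .
\]

Clearly $S_{k,p}$ is nondecreasing in $k$ and $S_{k,p}/k^2$ is nonincreasing. By \cite{RW1}, $pS_{1,p}\to8\pi e$. Let $S_{\infty,p}$ be the minimum over radial functions. For fixed $p$ we have $S_{k,p}\to S_{\infty,p}$ as $k\to\infty$. Indeed $S_{k,p}\le S_{\infty,p}$, and the minimizers have a subsequence converging, weakly in $H_0^1$ and strongly in $L^{p+1}$, to a radial function.

Radial functions in $H_0^1(A_L)$ satisfy $\int|\nabla f|^2\ge\frac{8\pi}L\|f\|_\infty^2$, by the Cauchy--Schwarz inequality in the variable $\log r$. Equality holds for $f=\hat v$. Since $\|f\|_{p+1}\le|A_L|^{1/(p+1)}\|f\|_\infty$ and $\|\hat v\|_{p+1}\to\|\hat v\|_\infty$, we get $S_{\infty,p}\to8\pi/L$.

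Set $a_p=\min\{b_p/p,\,(1-\frac1p)S_{\infty,p}\}$, so that $pa_p/b_p\to1$. Let $k=k(p)$ be the least integer with $S_{k,p}\ge a_p$. Then $k^2\ge a_p/S_{1,p}\to+\infty$, and
\[
a_p\le S_{k,p}\le\Big(\frac k{k-1}\Big)^2S_{k-1,p}\le\Big(\frac k{k-1}\Big)^2a_p .
\]
So $pS_{k,p}/b_p\to1$. Finally $S_{k,p}^{2/(p-1)}\to1$, because $1/p\le S_{k,p}\le C$. Therefore $\beta_p/b_p\to1$.
\end{proof}

\end{document}
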